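\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mprop}[mthm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfx}[theorem]{Definition}

\def\RR{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\Vol{\mathrm{Vol}}
\def\vol{\mathrm{vol}}
\def\tr{\mathrm{tr}}
\def\Id{\mathrm{Id}}
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\SO{\mathrm{SO}}
\def\cD{\mathcal{D}}
\def\cV{\mathcal{V}}
\def\cE{\mathcal{E}}
\def\eps{\varepsilon}

\title[Minimizing volume of AdS manifolds]{Minimizing the volume of globally hyperbolic anti-de Sitter manifolds in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anti-de Sitter manifolds, volume, scalar curvature, rigidity}
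\subjclass{53C50, 53C42, 53C24}

\begin{document}

\begin{abstract}
We prove that a maximal globally hyperbolic anti-de Sitter $4$-manifold with compact Cauchy hypersurface $N$ has volume at least $\frac43v_3\|N\|$, with equality exactly in the Fuchsian case. This settles a conjecture of Mondello and Tholozan in dimension $4$. In every dimension $d+1\geq4$, we prove that Fuchsian manifolds are strict local minima of the volume, and that the excess of volume vanishes there to order exactly $d+1$.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{anti-de Sitter} (AdS) manifold is a Lorentzian manifold of sectional curvature $-1$. It is \emph{maximal globally hyperbolic Cauchy-compact} (MGHC) if it has a closed spacelike Cauchy hypersurface and no proper globally hyperbolic AdS extension. Our manifolds are connected, space and time oriented, and of dimension $d+1$.

An MGHC AdS manifold $M$ is \emph{Fuchsian} if one of its Cauchy hypersurfaces is totally geodesic. This hypersurface is then a hyperbolic manifold $(N,g)$, and $M$ is $N\times(-\frac\pi2,\frac\pi2)$ with the metric $\cos^2(t)g-dt^2$. Hence
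\[
\Vol(M)=c_d\Vol(N),\qquad c_d:=\int_{-\pi/2}^{\pi/2}\cos^d t\,dt .
\]
Answering a question from \cite{Open}, Mondello and Tholozan \cite{MT} proved that Fuchsian manifolds are the only minimizers of the volume when $d=2$. They proposed the following extension.

\begin{conj}[{\cite[Conjecture B]{MT}}]
If the Cauchy hypersurface of an MGHC AdS manifold $M$ of dimension $d+1\geq4$ is homeomorphic to a closed hyperbolic manifold $N$, then $\Vol(M)\geq c_d\Vol(N)$, with equality only if $M$ is Fuchsian.
\end{conj}

The constant printed in \cite{MT} is $c_2=\frac\pi2$. Since $c_d<c_2$ for $d\geq3$, the Fuchsian case forces us to replace it by $c_d$. Note that $c_3=\frac43$.

Our first result proves the conjecture in dimension $4$, with no assumption on the topology. We write $\|N\|$ for the simplicial volume of $N$ and $v_3$ for the volume of the regular ideal tetrahedron. Thus $v_3\|N\|$ is the hyperbolic volume when $N$ is a hyperbolic $3$-manifold.

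\begin{mthm}\label{thmA}
Let $M$ be an MGHC AdS $4$-manifold with Cauchy hypersurface $N$. Then
\[
\Vol(M)\geq\frac43\,v_3\|N\| ,
\]
and equality holds if and only if $M$ is Fuchsian.
\end{mthm}

This also answers \cite[Question C]{MT} for all closed hyperbolic $3$-manifolds. Our second result proves the conjecture near the Fuchsian manifold, in every dimension. Let $b(M)$ be the maximum of the norm of the shape operator on the maximal Cauchy hypersurface of $M$. It vanishes exactly when $M$ is Fuchsian.

\begin{mthm}\label{thmB}
Let $N$ be a closed hyperbolic manifold of dimension $d\geq3$. There are a constant $C>1$ and a neighbourhood $U$ of the Fuchsian representation $\pi_1N\to\SO_0(d,2)$ such that every MGHC AdS manifold $M\cong N\times\RR$ with holonomy in $U$ satisfies
\[
C^{-1}\,b(M)^{d+1}\leq\Vol(M)-c_d\Vol(N)\leq C\,b(M)^{d+1}.
\]
\end{mthm}

Non-Fuchsian deformations exist, for instance by bending along totally geodesic hypersurfaces (compare \cite{JM}). Theorem \ref{thmB} shows that the second variation of the volume does not detect them.

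The volume in dimension $3$ was first studied by Bonsante, Seppi and Tamburelli \cite{BST}. In higher dimension, non-sharp volume bounds were obtained by Mazzoli and Viaggi \cite{MV}. The argument of \cite{MT} uniformizes each leaf of the constant mean curvature (CMC) foliation. We instead compare $\Vol(M)$ with the signed volume swept out by the normal geodesics of a single hypersurface.

\begin{itemize}
\item For Theorem \ref{thmA}, we deform the maximal hypersurface to one with scalar curvature at least $-6$, and close to $-6$ on average. Perelman's theorem bounds its volume. We then deform it to an almost convex hypersurface, keeping control of the sign of its Gauss--Kronecker curvature. The existence of closed hypersurfaces of prescribed scalar curvature is delicate \cite{Ger,BS}, so we work with uniformly elliptic approximations.
\item For Theorem \ref{thmB}, the leading term of the volume is governed by flat spacetimes, and is akin to the covolume of \cite{BF}. We find its sign by a weighted version of the Bochner argument for the rigidity of hyperbolic metrics, in the spirit of the mixed Hodge--Riemann relations \cite{Tim}.
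\end{itemize}

We do not prove the conjecture for $d\geq4$ far from the Fuchsian manifold. There we only obtain it up to a factor which does not depend on the dimension.

\begin{mprop}\label{propC}
Under the hypotheses of the conjecture, $\Vol(M)>\frac12c_d\Vol(N)$.
\end{mprop}

\subsection*{Structure of the paper}
In Section \ref{sec:defects} we define the volume defects of a Cauchy hypersurface and prove Proposition \ref{propC}. Theorem \ref{thmA} is proved in Section \ref{sec:four} and Theorem \ref{thmB} in Section \ref{sec:local}. These last two sections are independent of each other.

\section{MGHC AdS manifolds and their volume defects}\label{sec:defects}

In this section we fix the notation and split $\Vol(M)$ into a curvature integral and two error terms.

\subsection{Cauchy hypersurfaces}
Let $\Sigma\subset M$ be a smooth spacelike Cauchy hypersurface, with future unit normal $\nu$ and shape operator $B=\nabla\nu$. This sign is opposite to that of \cite{MT}. Let $\lambda_1\geq\dots\geq\lambda_d$ be the eigenvalues of $B$, let $\sigma_j$ be their elementary symmetric functions, and set
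\[
m_j(\Sigma):=\int_\Sigma\sigma_j .
\]
In particular $m_0(\Sigma)=\Vol(\Sigma)$. The tensor $B$ is Codazzi, and the principal planes have curvature $-1-\lambda_i\lambda_j$.

If $\Sigma$ moves with normal velocity $f\nu$, then
\begin{equation}\label{eq:varB}
\dot B=\nabla^2f-f\,(B\circ B+\Id),\qquad \dot{\vol}=f\sigma_1\,\vol .
\end{equation}
The Newton tensors of $B$ are divergence free, so these equations give Reilly's formula \cite{Rei}:
\begin{equation}\label{eq:reilly}
\dot m_j=\int_\Sigma f\,\big((j+1)\sigma_{j+1}-(d-j+1)\sigma_{j-1}\big).
\end{equation}

\begin{theorem}[Andersson--Barbot--B\'eguin--Zeghib \cite{ABBZ}]
Every MGHC AdS manifold has a smooth proper time function $T:M\to\RR$ whose level set $T^{-1}(\tau)$ is a Cauchy hypersurface with $\sigma_1\equiv-\tau$, for every $\tau\in\RR$.
\end{theorem}

We call $\Sigma_0=T^{-1}(0)$ the \emph{maximal hypersurface}. By the maximum principle, it is the only Cauchy hypersurface with $\sigma_1\equiv0$.

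\subsection{The volume defects}
The normal flow of $\Sigma$ has Jacobian $J(t)=\det(\cos t\,\Id+\sin t\,B)$. Put
\[
p_\Sigma(t):=\int_\Sigma J(t)=\sum_{j=0}^dm_j(\Sigma)\cos^{d-j}t\,\sin^jt ,
\]
and denote by $I^+(\Sigma)$ and $I^-(\Sigma)$ the future and the past of $\Sigma$.

Suppose that $E_t:=\cos t\,\Id+\sin t\,B$ is positive for $0\leq t<t_0$. Then $g_\Sigma(E_t\cdot,E_t\cdot)-dt^2$ is a globally hyperbolic AdS metric with the Cauchy data of $\Sigma$. It embeds in $M$ by maximality, and so
\begin{equation}\label{eq:lower}
\Vol(I^+(\Sigma))\geq\int_0^{t_0}p_\Sigma(t)\,dt .
\end{equation}
On the other hand, every point of $M$ is reached from $\Sigma_0$ by a maximizing normal geodesic, which has no interior focal point. Since $B$ is traceless on $\Sigma_0$, this geodesic has length at most $\frac\pi2$. Therefore
\begin{equation}\label{eq:upper}
\Vol(M)\leq\int_{\Sigma_0}\int_{-\pi/2}^{\pi/2}|J(t)|\,dt<\infty .
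\end{equation}

\begin{dfx}
The \emph{signed volume} and the \emph{volume defects} of $\Sigma$ are
\[
S(\Sigma):=\int_{-\pi/2}^{\pi/2}p_\Sigma(t)\,dt,\qquad
\cD^\pm(\Sigma):=\Vol(I^\pm(\Sigma))-\int_0^{\pi/2}p_\Sigma(\pm t)\,dt .
\]
\end{dfx}

Reversing the time orientation changes the sign of $B$, preserves $S$ and exchanges $\cD^+$ with $\cD^-$. For every $\Sigma$ we have
\begin{equation}\label{eq:split}
\Vol(M)=S(\Sigma)+\cD^+(\Sigma)+\cD^-(\Sigma).
\end{equation}

\begin{lemma}\label{lem:varD}
If $\Sigma$ moves with normal velocity $f\nu$, then $\dot\cD^+=-\int_\Sigma f\det B$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:reilly} says that $\dot p_\Sigma(t)=\int_\Sigma f\,\partial_tJ(t)$. So the derivative of $\int_0^{\pi/2}p_\Sigma$ is $\int_\Sigma f(\det B-1)$. The derivative of $\Vol(I^+(\Sigma))$ is $-\int_\Sigma f$.
\end{proof}

\begin{lemma}\label{lem:convex}
Suppose that $B\geq-\theta\,\Id$ on $\Sigma$, with $0\leq\theta\leq1$. Then
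\[
|m_d(\Sigma)|\leq C\Vol(M),\qquad \cD^+(\Sigma)+\theta\,m_d(\Sigma)\geq-C\theta^2\Vol(M),
\]
where $C$ depends only on $d$. In particular $\cD^+(\Sigma)\geq0$ if $B\geq0$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:lower} applies with $t_0=\frac\pi2-\theta>\frac12$. Hence $p_\Sigma$ is positive on $[0,\frac12]$, and its integral there is at most $\Vol(M)$. All norms on a finite-dimensional space are equivalent, so $|m_j|\leq C\Vol(M)$ for every $j$. It follows that $|p_\Sigma-m_d|\leq C\theta\Vol(M)$ on $[t_0,\frac\pi2]$. We conclude because $\cD^+\geq-\int_{t_0}^{\pi/2}p_\Sigma$, again by \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propC}]
On $\Sigma_0$ the Gauss equation gives $\Ric\geq-(d-1)$, so $\Vol(\Sigma_0)\geq\Vol(N)$ by \cite{BCG}. Moreover $|B|^2\leq d$ by \cite{Ish}.

Suppose that $a:=\sqrt d\,|\tan t|<1$. The numbers $x_i=\lambda_i\tan t$ satisfy $\sum x_i=0$ and $\sum x_i^2\leq a^2$. The function $(x-\log(1+x))/x^2$ is decreasing, so $\prod(1+x_i)\geq(1-a)e^a$. Applying \eqref{eq:lower} in both time directions, we get
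\begin{align*}
\frac{\Vol(M)}{\Vol(N)}&\geq\frac2{\sqrt d}\int_0^1(1-a)e^a\Big(1+\frac{a^2}d\Big)^{-1-d/2}da\\
&\geq\frac2{\sqrt d}\int_0^1(1-a)e^{a-a^2/2}\Big(1-\frac{a^2}d\Big)da
\geq\frac2{\sqrt d}\Big(\sqrt e-1-\frac{\sqrt e}{12d}\Big).
\end{align*}
For $d\geq3$, the last expression is at least $2(\sqrt e-1)(d+\frac12)^{-1/2}$. Finally $c_d\leq\sqrt{2\pi}\,(d+\frac12)^{-1/2}$ by \cite{Kaz}, and $\sqrt{2/\pi}\,(\sqrt e-1)>0.51$.
\end{proof}

\section{Comparison with the Fuchsian case in dimension $4$}\label{sec:four}

In this section $d=3$ and we prove Theorem \ref{thmA}. We need the following result, for which we also refer to \cite[Section 3]{AST} and \cite{KL}.

\begin{theorem}[Perelman \cite{Per}]\label{thm:perelman}
If a closed oriented Riemannian $3$-manifold $N$ has scalar curvature at least $-6$, then its volume is at least $v_3\|N\|$.
\end{theorem}

We have $S=\frac43m_0+\frac23m_2$, and \eqref{eq:reilly} reads
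\begin{equation}\label{eq:var3}
\begin{aligned}
\dot m_0&=\int f\sigma_1, &\dot m_1&=\int f(2\sigma_2-3),\\
\dot m_2&=\int f(3\sigma_3-2\sigma_1),\qquad &\dot m_3&=-\int f\sigma_2 .
\end{aligned}
\end{equation}
Thus $\dot S=2\int f\sigma_3$. By Lemma \ref{lem:varD}, the two numbers
\[
K^\pm:=\cD^\pm(\Sigma)+\tfrac12S(\Sigma)
\]
do not change when $\Sigma$ is deformed. We compute them on deformations of $\Sigma_0$. By \eqref{eq:split} we have $\Vol(M)=K^++K^-$, and we will bound each term separately.

\subsection{Hypersurfaces of prescribed curvature}

\begin{dfx}
Let $0<\eps\leq1$. A function $\Psi\geq0$ on symmetric $3\times3$ matrices is \emph{$\eps$-admissible} if it is smooth, convex and $\mathrm O(3)$-invariant, if $\Psi(0)=0$, and if the eigenvalues of its gradient lie in $[-1+\eps,1-\eps]$.
\end{dfx}

\begin{prop}\label{prop:pde}
\begin{enumerate}
\item If $\Psi$ is $\eps$-admissible, every Cauchy hypersurface with $\sigma_1=\Psi(B)$ satisfies $|B|\leq6/\sqrt\eps$.
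\item Let $(\Psi_u)_{u\in[0,1]}$ be a smooth family of $\eps$-admissible functions. Every Cauchy hypersurface solving $\sigma_1=\Psi_0(B)$ extends to a smooth family of Cauchy hypersurfaces solving $\sigma_1=\Psi_u(B)$.
\item If $\partial_u\Psi_u\geq0$, the normal speed of this family satisfies $f\leq0$. Moreover $f<0$ on every hypersurface of the family on which $(\partial_u\Psi_u)(B)\not\equiv0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $G=\Id-\nabla\Psi(B)$. By invariance, $G$ is diagonal in any orthonormal eigenbasis of $B$. Its eigenvalues $G_i$ lie in $[\eps,2]$. By convexity,
\[
\sum_iG_i\lambda_i=\Psi(B)-\langle\nabla\Psi(B),B\rangle\leq\Psi(0)=0 .
\]
Consider a point where $\lambda_1$ is maximal. There $\nabla_i\nabla_iB_{11}\leq0$ for all $i$. Differentiating the equation twice and using convexity gives $\sum_iG_i\nabla_1\nabla_1B_{ii}\geq0$. By the Codazzi and Gauss equations,
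\[
\nabla_i\nabla_iB_{11}-\nabla_1\nabla_1B_{ii}=(1+\lambda_1\lambda_i)(\lambda_i-\lambda_1).
\]
Multiplying by $G_i$ and summing, we obtain
\[
\lambda_1\sum_iG_i\lambda_i^2\leq\lambda_1\sum_iG_i+(\lambda_1^2-1)\sum_iG_i\lambda_i .
\]
So either $\lambda_1\leq1$ or $\eps\lambda_1^2\leq6$. Since $\sigma_1\geq0$, we have $|B|\leq\sqrt6\,\lambda_1$ everywhere, and (1) follows.

(2) and (3). By \eqref{eq:varB}, the linearized equation is
\[
\langle G,\nabla^2f\rangle-\langle G,B\circ B+\Id\rangle f=(\partial_u\Psi_u)(B).
\]
The operator on the left is elliptic, with negative coefficient of order zero. The strong maximum principle gives (3). The operator is also invertible, so solutions continue locally and uniquely in $u$. It remains to show that they stay in a compact set of the $C^\infty$ topology.

By (1), $B$ is bounded. Comparing mean curvatures at the extrema of $T|_\Sigma$ gives $|T|\leq\max|\sigma_1|$ on $\Sigma$. So $\Sigma$ stays in a compact part of $M$.

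We bound its slope with Bartnik's test function \cite{Bar}. Let $Z$ be the future unit normal of the CMC foliation, and let $v=-\langle\nu,Z\rangle\geq1$. Since $B$ is bounded, we have along $\Sigma$
\[
|dv|\leq C_1v^2,\qquad |dT|\geq C_2^{-1}\sqrt{v^2-1},
\]
with uniform constants. At a maximum point of $v\exp(2C_1C_2T)$ these inequalities give $2\sqrt{v^2-1}\leq v$, so $v\leq2$ there. Hence $v$ is bounded.

The solutions are therefore uniformly spacelike graphs over $\Sigma_0$, bounded in $C^2$. They solve a concave uniformly elliptic equation. The Evans--Krylov and Schauder estimates \cite[Chapters 6 and 17]{GT} bound all their derivatives.
\end{proof}

\subsection{Two deformations of the maximal hypersurface}
From now on, $C$ denotes constants which depend only on $M$. For $s\in[0,1)$ we write $\eps=1-s$ and set
\[
\psi_\eps(x):=\sqrt{x^2+\eps^2}-\eps,\qquad \Psi_s(B):=s\,\psi_\eps(|B|).
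\]
Note that $|x|-\eps\leq\psi_\eps(x)\leq|x|$. The function $\Psi_s$ is $\eps$-admissible, and $\partial_s\Psi_s(B)>0$ for $B\neq0$. Proposition \ref{prop:pde} gives a family $(\Sigma_s)_{s\in[0,1)}$ of solutions of $\sigma_1=\Psi_s(B)$. It starts at $\Sigma_0$ and moves towards the past.

\begin{lemma}\label{lem:first}
We have $\frac12S(\Sigma_s)\geq\frac23v_3\|N\|-C\sqrt\eps$. The function $s\mapsto m_3(\Sigma_s)$ is non-increasing. If $M$ is not Fuchsian, its derivative at $s=0$ is negative.
\end{lemma}

\begin{proof}
On $\Sigma_s$ we have $|B|\leq6/\sqrt\eps$, and so
\[
0\leq|B|-\sigma_1\leq\eps|B|+\eps\leq7\sqrt\eps .
\]
Since $2\sigma_2=\sigma_1^2-|B|^2$ and $\sigma_1\geq0$, this gives
\begin{equation}\label{eq:sigma2}
0\leq-\sigma_2\leq7\sqrt\eps\,|B|\leq42 .
\end{equation}
The family is monotone, so $\int ds\int_{\Sigma_s}|f|\leq\Vol(M)$. By \eqref{eq:var3} and \eqref{eq:sigma2}, $m_0$ is non-increasing and $m_1\leq87\Vol(M)$. Hence $\int_{\Sigma_s}|B|\leq m_1+7m_0\leq C$. Now \eqref{eq:sigma2} yields $m_2\geq-C\sqrt\eps$.

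The scalar curvature of $\Sigma_s$ is $-6-2\sigma_2\geq-6$. Thus $m_0\geq v_3\|N\|$ by Theorem \ref{thm:perelman}, and the first claim follows.

Finally, $\dot m_3=\int|f|\sigma_2\leq0$. If $M$ is not Fuchsian, then on $\Sigma_0$ we have $\sigma_2=-\frac12|B|^2\not\equiv0$, and $f<0$ by Proposition \ref{prop:pde}(3).
\end{proof}

The second deformation controls the defect of $\Sigma_s$. The parameter $\kappa_0$ below is needed only for the equality case.

\begin{lemma}\label{lem:second}
For all $s$ close enough to $1$ and all $\kappa_0\in[0,\frac12]$,
\[
\cD^+(\Sigma_s)+\kappa_0\,m_3(\Sigma_s)\geq-C(\kappa_0^2+\sqrt\eps).
\]
\end{lemma}

\begin{proof}
Fix $s$. The function $\Phi(B):=s\,\tr\,\psi_\eps(B)$ is $\eps$-admissible. Choose a smooth convex function $\chi$ on $\RR$ which vanishes on $(-\infty,0]$ and satisfies $0\leq\chi'\leq1$ and $\chi(x)\geq x-\eps$. For $\kappa\geq0$, put
\[
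\Psi_{s,\kappa}:=\Psi_s+\chi(\Phi-\Psi_s-2\kappa).
\]
The function $x+\chi(y-x)$ is convex and non-decreasing in each variable. It lies between $\max(x,y)-\eps$ and $\max(x,y)$. So $\Psi_{s,\kappa}$ is $\eps$-admissible, its gradient being a convex combination of $\nabla\Psi_s$ and $\nabla\Phi$. It is non-increasing in $\kappa$.

For some large $\kappa_1$, the hypersurface $\Sigma_s$ solves $\sigma_1=\Psi_{s,\kappa_1}(B)$. Proposition \ref{prop:pde} extends it to a family $(\Sigma_{s,\kappa})_{0\leq\kappa\leq\kappa_1}$ of solutions of $\sigma_1=\Psi_{s,\kappa}(B)$. Its speed with respect to $\kappa$ satisfies $f\geq0$.

Write $\|B\|_1=\sum|\lambda_i|$. On $\Sigma_{s,\kappa}$ we have $|B|\leq6/\sqrt\eps$ and $\sigma_1\geq0$, and the equation gives:
\begin{enumerate}
\item[(i)] $\sigma_1\leq s\|B\|_1$, and so $\lambda_3\leq0$;
\item[(ii)] $\sigma_1\geq\Psi_s(B)\geq|B|-7\sqrt\eps$;
\item[(iii)] $\sigma_1\leq\max(|B|,\|B\|_1-2\kappa)$;
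\item[(iv)] $\sigma_1\geq\|B\|_1-2\kappa-C\sqrt\eps$, and so $\lambda_3\geq-\kappa-C\sqrt\eps$.
\end{enumerate}
We claim that, for $\kappa\geq\kappa_0$,
\begin{equation}\label{eq:sign}
\sigma_3+\kappa_0\sigma_2\leq C\sqrt\eps\qquad\text{on }\Sigma_{s,\kappa}.
\end{equation}

Suppose first that $\lambda_2<0$. As $0\leq\lambda_1\leq|B|$, (ii) gives $|\lambda_2|+|\lambda_3|\leq7\sqrt\eps$. Hence $\sigma_3\leq49\eps\lambda_1\leq C\sqrt\eps$ and $\sigma_2\leq\lambda_2\lambda_3\leq49\eps$.

Suppose now that $\lambda_2\geq0$. Then $\sigma_3\leq0$ by (i), so we may assume that $\sigma_2>0$. This means $\sigma_1>|B|$, and (iii) gives $\lambda_3\leq-\kappa$. Since $\sigma_2\leq\lambda_1\lambda_2$, we get $\sigma_3\leq-\kappa\lambda_1\lambda_2\leq-\kappa_0\sigma_2$. This proves \eqref{eq:sign}.

By Lemma \ref{lem:varD} and \eqref{eq:var3}, for $\kappa\geq\kappa_0$ we have
\[
\frac d{d\kappa}(\cD^++\kappa_0m_3)(\Sigma_{s,\kappa})=-\int f(\sigma_3+\kappa_0\sigma_2)\geq-C\sqrt\eps\int f .
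\]
The family sweeps out a volume at most $\Vol(M)$. Integrating from $\kappa_0$ to $\kappa_1$, we find
\[
(\cD^++\kappa_0m_3)(\Sigma_s)\geq(\cD^++\kappa_0m_3)(\Sigma_{s,\kappa_0})-C\sqrt\eps .
\]
By (iv), Lemma \ref{lem:convex} applies to $\Sigma_{s,\kappa_0}$ with $\theta=\kappa_0+C\sqrt\eps$. It bounds the right-hand side from below by $-C(\kappa_0^2+\sqrt\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Evaluate $K^+$ on $\Sigma_s$. Lemmas \ref{lem:first} and \ref{lem:second} give
\begin{equation}\label{eq:K}
K^+\geq\tfrac23v_3\|N\|-\kappa_0\,m_3(\Sigma_s)-C(\kappa_0^2+\sqrt\eps).
\end{equation}
Taking $\kappa_0=0$ and letting $s\to1$, we obtain $K^+\geq\frac23v_3\|N\|$. Reversing time gives the same bound for $K^-$. So $\Vol(M)\geq\frac43v_3\|N\|$, and equality holds if $M$ is Fuchsian.

Suppose that $M$ is not Fuchsian. Reversing time if necessary, we may assume that $m_3(\Sigma_0)\leq0$. By Lemma \ref{lem:first}, there is $\eta>0$ such that $m_3(\Sigma_s)\leq-\eta$ for all $s\geq\frac12$. Letting $s\to1$ in \eqref{eq:K} gives
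\[
K^+\geq\tfrac23v_3\|N\|+\kappa_0\eta-C\kappa_0^2 .
\]
For small $\kappa_0>0$ this exceeds $\frac23v_3\|N\|$. So the inequality is strict.
\end{proof}

\section{Comparison near the Fuchsian case}\label{sec:local}

In this section $(N,g)$ is a closed oriented hyperbolic manifold of dimension $d\geq3$. We first prove an inequality for Codazzi tensors on $N$. We then show that it controls the leading term of the volume.

\subsection{Double forms}
A \emph{double form} of type $(p,q)$ is a section of $\Lambda^pT^*N\otimes\Lambda^qT^*N$. Double forms are multiplied by taking the wedge product in each factor, and all products and powers of tensors below have this meaning. A bar denotes the exchange of the two factors.

Symmetric $2$-tensors have type $(1,1)$ and commute with each other. We identify forms of type $(d,d)$ with functions by setting $g^d=1$. A product of $d$ symmetric tensors is then their mixed discriminant. It is non-negative if all its factors are, and $\binom djA^jg^{d-j}=\sigma_j(A)$.

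We use Alexandrov's inequality \cite[Section 5.5]{Sch} in the following form. If $Y$ is a product of $d-2$ positive definite tensors, $A$ is positive definite and $k$ is symmetric, then
\begin{equation}\label{eq:alex}
kAY=0\quad\Longrightarrow\quad k^2Y\leq0 .
\end{equation}

Let $D=\sum_a(e^a\otimes1)\nabla_a$ and $\bar D=\sum_a(1\otimes e^a)\nabla_a$ be the two covariant exterior derivatives. They satisfy the graded Leibniz rule and Stokes' formula, and both kill Codazzi tensors. In curvature $-1$, the Ricci identity gives $D\bar Dk=\bar DDk$ for a symmetric tensor $k$. For a $1$-form $\xi$, viewed as a form of type $(1,0)$ or as a vector field, it gives
\begin{equation}\label{eq:lie}
D(\mathcal L_\xi g)=\bar DD\xi+2\xi g .
\end{equation}

On functions and on symmetric tensors, define
\[
L:=D\bar D-g .
\]
For a function $f$, the tensor $Lf=\nabla^2f-fg$ is Codazzi. If $A$ is Codazzi, then $L(fA)=(Lf)A$.

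For any metric $g'$, put $F(g')=-2\Rm(g')-g'^2$, where the curvature tensor is normalized so that $F$ vanishes on hyperbolic metrics. The Gauss equation of a hypersurface of $M$ reads $F=B^2$. The linearization of $F$ at $g$ is $L$. In particular $L(\mathcal L_\xi g)=0$.

Let $W$, $Y$, $Z$ be products of $d-3$, $d-2$, $d-1$ Codazzi tensors. For symmetric tensors $k,k'$ and functions $\varphi,f$, integration by parts gives
\begin{align}
\int k\,(Lk')\,W&=\int(Dk\,\bar Dk'-kk'g)W=\int k'\,(Lk)\,W,\label{eq:ibp1}\\
\int(Lk)\,Y&=-\int kgY,\label{eq:ibp2}\\
\int\varphi\,(Lf)\,Z&=-\int(d\varphi\otimes df+\varphi fg)Z.\label{eq:ibp3}
\end{align}

\begin{lemma}\label{lem:HR}
Let $A$ be a positive definite Codazzi tensor, and let $W=A^{j-3}g^{d-j}$ with $3\leq j\leq d$. Let $k$ be a symmetric tensor with $(Lk)AW=0$. Then there is a smooth $\xi$ such that $k'=k+\mathcal L_\xi g$ satisfies
\[
k'gAW=0\qquad\text{and}\qquad\int k\,(Lk)\,W\geq-\int k'^2gW\geq0 .
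\]
\end{lemma}

\begin{proof}
We choose $\xi$ so that $(Dk')AW=0$. By \eqref{eq:lie}, the weak form of this equation is
\[
\int(D\xi\,\bar D\bar\eta+2\xi\bar\eta\,g)AW=-\int\bar\eta\,(Dk)AW\qquad\text{for all $1$-forms $\eta$.}
\]
Take $\eta=\xi$ and diagonalize $A$. The integrand on the left is then a combination, with positive coefficients, of the squares of all the components of $d\xi$ and $\xi$. So there is a solution with $\xi,d\xi\in L^2$.

Let $\Theta$ be the positive definite tensor defined by $\langle\Theta\xi,\eta\rangle=\xi\bar\eta\,gAW$. Testing with exact forms $\eta$ shows that $\mathrm{div}(\Theta\xi)$ is smooth. Together with the equation, this forms an elliptic system for $\xi$, so $\xi$ is smooth.

Applying $\bar D$ to $(Dk')AW=0$ gives $(Lk'+gk')AW=0$. Since $Lk'=Lk$, we get $k'gAW=0$. Thus $k'^2gW\leq0$ by \eqref{eq:alex}.

By \eqref{eq:ibp1}, we have $\int k(Lk)W=\int k'(Lk')W$, and it remains to show that $Dk'\,\bar Dk'\,W\geq0$. Work in an orthonormal eigenbasis of $A$, with eigenvalues $\alpha_a$. Write
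\[
Dk'=\sum_{a<b}\sum_c\gamma_{abc}\,e^{ab}\otimes e^c,\qquad w_{abc}:=(e^{abc}\otimes e^{abc})W\geq0,
\]
with $\gamma_{abc}$ skew in $a,b$. Note that $w_{abc}=0$ if two indices coincide. Expanding the product, we find
\[
Dk'\,\bar Dk'\,W=\sum_{a<b}\sum_cw_{abc}\gamma_{abc}^2-\sum_a\sum_{b,c}w_{abc}\gamma_{abb}\gamma_{acc}.
\]
The condition $(Dk')AW=0$ says that $\sum_{b,c}w_{abc}\gamma_{abb}\alpha_c=0$ for each $a$. Apply \eqref{eq:alex} in the hyperplane $e_a^\perp$ to the diagonal tensor with entries $\gamma_{abb}$. It gives $\sum_{b,c}w_{abc}\gamma_{abb}\gamma_{acc}\leq0$, as required.
\end{proof}

\subsection{The model problem}
Fix a traceless Codazzi tensor $A_0$ and a symmetric tensor $k_0$ such that $Lk_0=A_0^2$. For a smooth function $h$, set
\[
A_h:=A_0+Lh,\qquad k_h:=k_0+2hA_0+h\,Lh,\qquad \cV^+(h):=\int k_hA_h^{d-1}.
\]
Then $Lk_h=A_h^2$. Since $\frac d{du}k_{uh}=2hA_{uh}$, formula \eqref{eq:ibp1} gives
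\begin{equation}\label{eq:varV}
\frac d{du}\cV^+(uh)=(d+1)\int h\det A_{uh}.
\end{equation}
Let $\cV^-$ be the functional defined in the same way by $-A_0$ and $k_0$. Our aim is the following statement.

\begin{prop}\label{prop:model}
If $A_0\neq0$, there are smooth functions $h,h'$ such that $A_0+Lh>0$, $-A_0+Lh'>0$ and $\cV^+(h)+\cV^-(h')>0$.
\end{prop}

Put $c=\max|A_0|$ and $a_j(h)=\int A_h^jg^{d-j}$. In this subsection, $C$ denotes constants which depend only on $N$ and $c$. If $A_h>0$ and $|h|\leq c+2$, then \eqref{eq:ibp3} gives
\[
a_j(h)=\int(A_0-hg)A_h^{j-1}g^{d-j}\leq(2c+2)\,a_{j-1}(h).
\]
Hence $a_j(h)\leq C$ for all $j$.

\begin{lemma}\label{lem:flat}
There are smooth functions $h_n$ with $A_{h_n}>0$, $-c-1\leq h_n\leq0$ and $a_d(h_n)\to0$.
\end{lemma}

\begin{proof}
On $\HH^d$ we can write $A_0=Lu_0$ for some function $u_0$. For $\gamma\in\pi_1N$, the functions $u_0\circ\gamma-u_0$ are restrictions of linear forms on $\RR^{d,1}$. They define a cocycle, and hence an affine deformation of $\pi_1N$.

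Andersson \cite{And} proved that the future complete flat MGHC spacetime with this holonomy has Cauchy hypersurfaces of every positive constant mean curvature, and that these are strictly convex. The support function of such a hypersurface is $u_0+h$, where $h$ is a function on $N$. Its inverse shape operator is $A_h$.

So for each $n\geq1$ there is $h_n$ with $A_{h_n}>0$ and $\tr(A_{h_n}^{-1})=nd$. At a maximum of $h_n$ we have $0<\tr A_{h_n}\leq-d\,h_n$. At a minimum we have $A_{h_n}\geq(-c-h_n)g$, while the least eigenvalue of $A_{h_n}$ is at most $1$. This gives the bounds on $h_n$. Finally $a_d(h_n)=a_{d-1}(h_n)/n\to0$.
\end{proof}

\begin{lemma}\label{lem:key}
Suppose that $A_h>0$ and $-c-1\leq h\leq0$. Let $3\leq j\leq d$ and $0<t\leq1$. Put $A=A_{h-t}=A_h+tg$, $k=k_{h-t}$ and $W=A^{j-3}g^{d-j}$. Then
\[
\int kA^2W\geq C^{-1}t\,a_{j-1}(h)^2-C\big(a_j(h)+t^2\big).
\]
\end{lemma}

\begin{proof}
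The operator $f\mapsto(Lf)A^2W$ is elliptic, with negative coefficient of order zero. Let $f\geq0$ be the solution of $(Lf)A^2W=-A^3W$. The function $\varphi=c-h+t$ satisfies $L\varphi\leq-A$. So $f\leq\varphi\leq C$ by the maximum principle.

Put $\cE=\int fA^3W$. By \eqref{eq:ibp3}, $\cE\geq\int f^2gA^2W$. Since $0<A_h\leq A$, we have $A^3W\leq A_h^jg^{d-j}+jt\,gA^2W$. By the Cauchy--Schwarz inequality, $\cE\leq Ca_j(h)+Ct\sqrt\cE$. Hence
\begin{equation}\label{eq:E}
\cE\leq C\big(a_j(h)+t^2\big).
\end{equation}

We have $L(k+fA)=A^2+(Lf)A$, so Lemma \ref{lem:HR} applies to $k+fA$. It gives a tensor $k'$ such that $Lk'=A^2+(Lf)A$, $k'gAW=0$ and
\begin{equation}\label{eq:N}
0\leq\mathcal N:=-\int k'^2gW\leq\int(k+fA)\,L(k+fA)\,W=\int kA^2W+\cE .
\end{equation}
Integrating $(Lk')gW$ and using \eqref{eq:ibp2} and \eqref{eq:ibp3}, we find
\begin{equation}\label{eq:a}
a_{j-1}(h)\leq\int gA^2W=\int f\,g^2AW-\int k'g^2W .
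\end{equation}

Consider the function $r=(g^2AW)/(gA^2W)$. As $A\geq tg$, we have $0<r\leq1/t$. Therefore $\int r\,g^2AW\leq C/t$. By the Cauchy--Schwarz inequality, the first term on the right of \eqref{eq:a} is at most $C\sqrt{\cE/t}$.

For the second term, note that $k'g^2W=k'(g-rA)gW$. Both $k'$ and $g-rA$ lie in the hyperplane $\{x: xgAW=0\}$. By \eqref{eq:alex}, the quadratic form $x\mapsto-x^2gW$ is non-negative on this hyperplane. Moreover
\[
-(g-rA)^2gW=r\,g^2AW-g^3W\leq r\,g^2AW .
\]
So the second term is at most $C\sqrt{\mathcal N/t}$, again by Cauchy--Schwarz.

Thus $t\,a_{j-1}(h)^2\leq C(\mathcal N+\cE)$. We conclude by \eqref{eq:N} and \eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Let $V^+$ be the supremum of $\cV^+(h)$ over the functions with $A_h>0$, and define $V^-$ likewise. Let $h_n$ be as in Lemma \ref{lem:flat}. For $j=d$, the left-hand side in Lemma \ref{lem:key} is $\cV^+(h-t)$. Hence
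\[
V^+\geq C^{-1}t\,\limsup_n a_{d-1}(h_n)^2-Ct^2\qquad\text{for all }t\in(0,1].
\]
So $V^+\geq0$, and $V^+=0$ forces $a_{d-1}(h_n)\to0$.

For $3\leq j<d$, the left-hand side in Lemma \ref{lem:key} equals $-a_{j+1}(h-t)\leq0$, by \eqref{eq:ibp2} with $Y=A^{j-1}g^{d-j-1}$. The same argument then shows that $a_j(h_n)\to0$ implies $a_{j-1}(h_n)\to0$. By descending induction, $V^+=0$ forces $a_2(h_n)\to0$. All this applies equally to $V^-$, with a sequence $h_n'$.

Suppose that $V^++V^-\leq0$. Then $V^+=V^-=0$. Put
\[
P=A_0+Lh_n,\qquad Q=-A_0+Lh_n',\qquad w=-h_n-h_n' .
\]
Then $P,Q>0$, $0\leq w\leq C$ and $P+Q=-Lw$. Both $\int P^2g^{d-2}$ and $\int Q^2g^{d-2}$ tend to $0$.

By \eqref{eq:ibp3}, we have $\int(P+Q)Z=\int w\,gZ$ for every product $Z$ of $d-1$ Codazzi tensors. Taking $Z=P^2g^{d-3}$ and $Z=Q^2g^{d-3}$, we see that $\int P^2Qg^{d-3}$ and $\int PQ^2g^{d-3}$ tend to $0$. Taking $Z=PQg^{d-3}$, we deduce that $\int wPQg^{d-2}\to0$. Hence $\int w(P+Q)^2g^{d-2}\to0$.

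On the other hand, two more applications of \eqref{eq:ibp3} give
\begin{align*}
\int w(P+Q)^2g^{d-2}&=-\int w\,(Lw)(P+Q)g^{d-2}\geq\int w^2(P+Q)g^{d-1}\\
&=-\int w^2(Lw)g^{d-1}\geq\int w^3 .
\end{align*}
Since $0\leq-h_n\leq w$, it follows that $h_n\to0$ in $L^3$. So $A_0$ is a weak limit of positive tensors. Being traceless, it vanishes. This contradicts our assumption.
\end{proof}

\subsection{The expansion of the volume}
By the Gauss equation, the signed volume of a hypersurface depends only on its induced metric $g'$:
\[
S(g')=\sum_{2i\leq d}\beta_i\int F(g')^i\,g'^{\,d-2i},\qquad
\beta_i:=\binom d{2i}\int_{-\pi/2}^{\pi/2}\cos^{d-2i}t\,\sin^{2i}t\,dt .
\]
Here the identification with functions and the integral are taken with respect to $g'$. We use this formula to define $S$ for all metrics on $N$. Note that $S(g)=c_d\Vol(N)$.

\begin{lemma}\label{lem:lovelock}
The derivative of $S$ at $g'$ in the direction $k$ is zero if $d$ is even, and is $\int k\,F(g')^{(d-1)/2}$ if $d$ is odd.
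\end{lemma}

\begin{proof}
The derivative of $\int\Rm^i\,g'^{\,d-2i}$ is $\frac{d-2i}2\int k\,\Rm^i\,g'^{\,d-2i-1}$. This is the first variation formula for the Gauss--Bonnet curvatures \cite{Lab}. By the binomial formula, the derivative of $\int F^ig'^{\,d-2i}$ is
\[
\frac{d-2i}2\int k\,F^i\,g'^{\,d-2i-1}-i\int k\,F^{i-1}g'^{\,d-2i+1}.
\]
Since $(d-2i)\beta_i=(2i+2)\beta_{i+1}$ for $2i+2\leq d$, the sum telescopes. Nothing is left if $d$ is even. If $d$ is odd, one term is left, with coefficient $\frac12\beta_{(d-1)/2}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $M_n$ be non-Fuchsian manifolds whose holonomies converge to the Fuchsian one, and put $b_n=b(M_n)$. It is enough to show that, along a subsequence, $b_n^{-d-1}(\Vol(M_n)-c_d\Vol(N))$ stays between two positive constants.

{\bf Convergence.}
By the Ehresmann--Thurston principle, these holonomies are realized by AdS metrics on $N\times[-1,1]$ which converge smoothly to the Fuchsian metric. The Jacobi operator $\Delta-d$ of $N\times\{0\}$ is invertible. So the implicit function theorem gives maximal hypersurfaces $\Sigma_n$, whose metrics and shape operators $(g_n,B_n)$ converge smoothly to $(g,0)$. An MGHC AdS manifold is determined by its holonomy \cite{Mess,BM}, so $\Sigma_n$ is the maximal hypersurface of $M_n$.

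The trace and Codazzi equations form an elliptic system. Hence, along a subsequence, $B_n/b_n$ converges smoothly to a traceless Codazzi tensor $A_0\neq0$.

After pulling back by diffeomorphisms which converge smoothly to the identity, we may assume that the identity map $(N,g_n)\to(N,g)$ is harmonic. In this gauge, the equation
\[
\Ric(g_n)+(d-1)g_n=B_n\circ B_n
\]
is elliptic in $g_n$. Its linearization at $g$ is the Einstein operator $\frac12\nabla^*\nabla-\mathring R$, which is invertible for a hyperbolic metric in dimension $d\geq3$ (Koiso, see \cite[Chapter 12]{Bes}). So $g_n-g=O(b_n^2)$ in every $C^m$ norm. Along a further subsequence, $(g_n-g)/b_n^2$ converges smoothly to a tensor $k_0$. The Gauss equation $F(g_n)=B_n^2$ gives $Lk_0=A_0^2$ in the limit.

{\bf The signed volume.}
We have $F(g+u(g_n-g))=u\,b_n^2A_0^2+o(b_n^2)$, uniformly for $u\in[0,1]$. Integrating Lemma \ref{lem:lovelock} in $u$ gives
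\begin{equation}\label{eq:S}
S(\Sigma_n)=c_d\Vol(N)+\big(1-(-1)^d\big)\frac{b_n^{d+1}}{d+1}\,\cV^+(0)+o(b_n^{d+1}).
\end{equation}

{\bf The upper bound.}
On $\Sigma_n$, the Jacobian $J(t)$ can be negative only when $\cos t\leq b_n$, and then $|J(t)|\leq(2b_n)^d$. By \eqref{eq:upper} and \eqref{eq:S},
\[
\Vol(M_n)\leq S(\Sigma_n)+O(b_n^{d+1})=c_d\Vol(N)+O(b_n^{d+1}).
\]

{\bf The lower bound.}
Let $h,h'$ be given by Proposition \ref{prop:model}. For $u\in[0,1]$, let $\Sigma_n^u$ be the normal graph of $u\,b_nh$ over $\Sigma_n$. By \eqref{eq:varB}, its shape operator is $b_nA_{uh}+o(b_n)$. Its normal speed is $b_nh+o(b_n)$.

Since $A_h>0$, the hypersurface $\Sigma_n^1$ has positive shape operator for large $n$. Thus $\cD^+(\Sigma_n^1)\geq0$ by Lemma \ref{lem:convex}. Now Lemma \ref{lem:varD} and \eqref{eq:varV} give
\[
\cD^+(\Sigma_n)\geq\frac{b_n^{d+1}}{d+1}\big(\cV^+(h)-\cV^+(0)\big)+o(b_n^{d+1}).
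\]
Reversing time gives the same bound for $\cD^-(\Sigma_n)$, with $\cV^-$ and $h'$ in place of $\cV^+$ and $h$.

We add these two bounds to \eqref{eq:S} and use \eqref{eq:split}. The values at $0$ cancel, because $\cV^-(0)=(-1)^{d-1}\cV^+(0)$. We are left with
\[
\Vol(M_n)-c_d\Vol(N)\geq\frac{b_n^{d+1}}{d+1}\big(\cV^+(h)+\cV^-(h')\big)+o(b_n^{d+1}),
\]
and $\cV^+(h)+\cV^-(h')>0$.
\end{proof}

\end{document}
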